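\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\qed}{{\large $\Box$}}
\def\proof{\noindent{\rm\bf Proof:\quad}}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\cL{{\cal L}}\def\cR{{\cal R}}\def\cX{{\cal X}}\def\cZ{{\cal Z}}
\def\bn{{\bf n}}\def\bp{{\bf p}}\def\bx{{\bf x}}
\def\wt{{\rm wt}}\def\eps{\varepsilon}
\def\av#1{\left\langle#1\right\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{\bf A quiver parametrization for the map series, and its algebraicity
on orientable and nonorientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
We determine when the Jack symmetric function series of Goulden and Jackson,
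which records all three degree distributions of a hypermap, has an algebraic
genus expansion. Let the three sequences of degree weights be the coefficients
of general rational functions of degrees $d_1,d_2,d_3$. We prove that the
series is algebraic in every genus, and for every value of the Jack parameter,
if and only if
\begin{equation}\label{ade}
\frac1{d_1}+\frac1{d_2}+\frac1{d_3}>1.
\end{equation}
Two values of the parameter give the corresponding statements for orientable
and nonorientable surfaces. For instance, on each nonorientable surface the
rooted triangulations with no vertex of valence less than five have an
algebraic generating series. This is the case $(2,3,5)$, and it is governed by
the root system $E_8$.

We first recall how the series arises and what is known about it.

\subsection{The orientable and nonorientable cases}
Goulden, Harer and Jackson~\cite{GHJ} obtained the Euler characteristics of
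the moduli spaces of complex and real curves from a single map series
$M_\gamma$, and conjectured that $b=\gamma^{-1}-1$ has a geometric meaning. An
interpretation has been given by Chidambaram, Garcia-Failde, Giacchetto and
Osuga~\cite{CGGO}. The series $M_\gamma$ records the valences of the vertices,
but only the number of faces. It is a specialization of a series $H$, due to
Goulden and Jackson~\cite{GJ1}, that records the degrees of the vertices,
hyperedges and faces of a hypermap. Their $b$-conjecture asserts that the
coefficients of $H$ are polynomials in $b$ with nonnegative integer
coefficients. Polynomiality was proved by Do\l\k{e}ga and F\'eray~\cite{DF},
and integrality by Mozgovoy~\cite{Mo}. Positivity is known, through the work of
La~Croix~\cite{LC} and of Chapuy and Do\l\k{e}ga~\cite{CD}, when one of the
three distributions is recorded only through its number of parts. We do not
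settle positivity in general. Our subject is the nature of $H$ once this
restriction is removed.

The same restriction underlies the classical enumeration of maps in a fixed
surface, by Bender and Canfield~\cite{BC}, Gao~\cite{Gao}, and Arqu\`es and
Giorgetti~\cite{AG}. In the notation above, it says that some $d_i$ is $1$.
Without it, the usual equations obtained by deleting the root edge no longer
close. Maps with weights on both vertices and faces were studied, in the
orientable case, through character expansions by Di~Francesco and
Itzykson~\cite{DI} and by Kazakov, Staudacher and Wynter~\cite{KSW}.
Bernardi~\cite{Be} obtained algebraic equations for nonseparable planar
triangulations with valences at least three, or at least four. We know of no
comparable published result for nonorientable surfaces, or for general $b$.

\subsection{The quiver parametrization}
Our starting point is that, with rational weights, $H$ can be rewritten as a
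sum over tuples of partitions indexed by the nodes of a star with three arms.
This follows from a formula of Carlsson and Okounkov~\cite{CO}. The sum is the
instanton partition function of an abelian quiver gauge theory, and
(\ref{ade}) says that the star is a Dynkin diagram.

Such sums satisfy loop equations, the $qq$-character relations of
Nekrasov~\cite{Ne} (see also Nekrasov and Pestun~\cite{NP}, and Kimura and
Pestun~\cite{KP}). We use them in a contour integral form, as in
Kimura~\cite{Ki}, and include a proof of the version that we need. They are
finite expressions in the Dynkin case because only finitely many of the
relevant quiver varieties of Nakajima~\cite{Na} are nonempty. We then show
that, genus by genus, they are equations with one catalytic variable in the
sense of Bousquet-M\'elou and Jehanne~\cite{BJ}. It is known that Popescu's
theorem~\cite{Po} applies to systems of this kind (see Notarantonio and
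Yurkevich~\cite{NoY}).

Constraints of type $A$ for $b$-Hurwitz numbers were found by Chidambaram,
Do\l\k{e}ga and Osuga~\cite{CDO}. Condition~(\ref{ade}) plays a related role
in the work of Rossi~\cite{Rossi} on orbifold Gromov--Witten theory, and of
Borot and Eynard~\cite{BE} on a Chern--Simons matrix model.

\subsection{Organization of the paper}
Section~\ref{Sser} states the main theorem and its consequence for maps, and
shows that (\ref{ade}) is necessary. Section~\ref{Squi} expresses $H$ as a sum
attached to a star. The loop equations for this sum are derived in
Section~\ref{Sloop}. In Section~\ref{Salg} we expand them by genus and complete
the proof.

\section{The counting series for hypermaps}\label{Sser}

\subsection{Jack symmetric functions and hypermaps}
Let $\alpha=\gamma^{-1}=1+b$. Give the ring of symmetric functions the inner
product $\av{p_\lambda,p_\mu}=\delta_{\lambda,\mu}z_\lambda\alpha^{l(\lambda)}$.
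Let $J_\lambda$ be the Jack function in its integral
normalization~\cite[VI.10]{Mac}, regarded as a polynomial in the power sums,
and let $j_\lambda=\av{J_\lambda,J_\lambda}$. For three sequences
$\bp^{(i)}=(p^{(i)}_1,p^{(i)}_2,\ldots)$ set
\begin{equation}\label{ZH}
Z=\sum_\lambda t^{|\lambda|}
\frac{J_\lambda(\bp^{(1)})J_\lambda(\bp^{(2)})J_\lambda(\bp^{(3)})}{j_\lambda},
\qquad H=\alpha t\frac{\partial}{\partial t}\log Z.
\end{equation}
For $\lambda,\mu,\nu\vdash n$, let $h_{\lambda\mu\nu}(b)$ be the coefficient of
$t^np^{(1)}_\lambda p^{(2)}_\mu p^{(3)}_\nu$ in $H$, and call
$$g=n+2-l(\lambda)-l(\mu)-l(\nu)$$
the {\em Euler genus}. We use two known facts.
\begin{itemize}
\item $h_{\lambda\mu\nu}(1)$ is the number of rooted hypermaps whose vertex,
hyperedge and face degrees are given by $\lambda,\mu,\nu$, and
$h_{\lambda\mu\nu}(0)$ is the number of these that are
orientable~\cite{GJ1,GJ2}. The underlying surface has Euler characteristic
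$2-g$.
\item $h_{\lambda\mu\nu}(b)$ is a polynomial in $b$, of degree at most $g$,
with rational coefficients~\cite{DF}.
\end{itemize}
Thus the part of $H$ of Euler genus $g$ has the form
$$H_g=\sum_{j=0}^g b^jH_{g,j}.$$
The series for the orientable surface of Euler genus $g$ is $H_{g,0}$, and that
for the nonorientable surface is $H_{g,1}+\cdots+H_{g,g}$. Rooted maps, with
loops and multiple edges allowed, are obtained by setting
$p^{(3)}_k=\delta_{k,2}$, and then $t^2$ marks edges. The further
specialization $p^{(2)}_k=x$, for all $k$, gives $M_\gamma$.

\subsection{The algebraicity theorem}
The {\em general weights of order $d$} are defined by
\begin{equation}\label{order}
\sum_{k\ge1}p_kz^k=\frac{A_1z+\cdots+A_dz^d}{1+C_1z+\cdots+C_dz^d},
\end{equation}
where the $A_r$ and $C_r$ are indeterminates.

\begin{theorem}\label{main}
For $i=1,2,3$, let $\bp^{(i)}$ be the general weights of order $d_i\ge1$, in
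three disjoint sets of indeterminates. Let $\mathbb K$ be the field generated
over $\Q$ by these indeterminates and $t$.
\begin{enumerate}
\item If {\rm(\ref{ade})} holds, then $H_{g,j}$ is algebraic over $\mathbb K$
for all $g$ and $j$.
\item If {\rm(\ref{ade})} fails, then neither the series for the torus nor the
series for the Klein bottle is algebraic over $\mathbb K$.
\end{enumerate}
\end{theorem}

The solutions of (\ref{ade}) are, up to order, $(1,d,d')$, $(2,2,d)$,
$(2,3,3)$, $(2,3,4)$ and $(2,3,5)$.

We use freely the fact that algebraic power series are closed under ring
operations, differentiation, composition, and extraction of a coefficient with
respect to one variable. They are also closed under specialization $x=x_0$ of a
variable in which the coefficients are polynomial: one first divides the
equation by the highest possible power of $x-x_0$.

\begin{corollary}\label{maps}
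Fix a closed surface, orientable or not, and positive integers $d,d'$ with
$1/d+1/d'>1/2$. Count the rooted maps in this surface by edges, vertices,
faces, vertices of each valence less than $d$, and faces of each degree less
than $d'$. The resulting series is algebraic. So are the series for rooted
triangulations with all valences at least five, and for rooted
quadrangulations with all valences at least three.
\end{corollary}
\proof Both $y_1z+\cdots+y_{d-1}z^{d-1}+yz^d/(1-z)$ and $z^d$ are
specializations of~(\ref{order}). Apply Theorem~\ref{main} with the orders
$(d,d',2)$, $(5,3,2)$ and $(3,4,2)$. \hfill\qed

\subsection{The torus and the Klein bottle}
If (\ref{ade}) fails then, after reordering, $(d_1,d_2,d_3)$ is termwise at
least one of $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. Let $\sigma(m)$ be the sum of the
divisors of $m$. The Eisenstein series $\sum\sigma(m)t^m$ has the unit circle
as a natural boundary, so the second part of Theorem~\ref{main} follows by
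specialization from the next result.

\begin{proposition}
Let $(k_1,k_2,k_3)$ be one of these three triples, let $d=k_3$, and put
$p^{(i)}_k=\delta_{k,k_i}$. The series for the torus is
$\sum_{m\ge1}\sigma(m)t^{dm}$, and the series for the Klein bottle is $d$ times
this.
\end{proposition}
\proof The reflections in the sides of the Euclidean triangle with angles
$\pi/k_i$ generate a group $T\rtimes D$, where $T$ is a lattice and $D$ is
dihedral of order $2d$. The rooted hypermaps that contribute to $t^n$
correspond to its torsion free subgroups of index $2n$. The orientable ones
correspond to subgroups of $T$, and $T$ has $\sigma(m)$ subgroups of index
$m=n/d$.

Any other torsion free subgroup has image $\{1,\rho\}$ in $D$, where $\rho$ is
one of the $d$ reflections. Choose coordinates in which $\rho(x,y)=(x,-y)$ and
$T$ is either $\Z^2$ or $\{(x,y)\in\Z^2:x\equiv y\bmod 2\}$. The subgroup is
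generated by $c$ times the primitive vertical translation, together with a
glide reflection $(x,y)\mapsto(x+a,f-y)$, where $a,c\ge1$ and $(a,f)\in T$. Its
index is $2acd$, and for given $a,c$ there are $c$ inequivalent choices of $f$.
Summing over $ac=m$ gives $\sigma(m)$. \hfill\qed

\medskip
For $(2,4,4)$ and $m=1$ these are the four identifications of a square that
give a Klein bottle, listed in~\cite{GHJ}.

\section{Hypermaps and star-shaped quivers}\label{Squi}
From now on $\alpha>1$ is a fixed irrational number; the parameter is restored
by interpolation at the end.

\subsection{A sum over tuples of partitions}
Put
$$\kappa=\frac{\alpha-1}2,\qquad \eta=\frac{\alpha+1}2,\qquad
S(z)=\frac{z^2-\eta^2}{z^2-\kappa^2}.$$
Then $S$ is even, with residues $\alpha/b$ at $-\kappa$ and $-\alpha/b$ at
$\kappa$. The box $s$ in row $i$ and column $j$ of a diagram is given the
content $c(s)=\alpha(j-\frac12)-(i-\frac12)$. For any partition $\lambda$ let
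${\rm arm}_\lambda(s)=\lambda_i-j$ and ${\rm leg}_\lambda(s)=\lambda'_j-i$.
Define
$$E(N,x)=\exp\Big(\frac N\alpha\sum_{k\ge1}\frac{x^kp_k}{k}\Big)
\exp\Big((b-N)\sum_{k\ge1}x^{-k}\frac{\partial}{\partial p_k}\Big).$$
The following is the theorem of Carlsson and Okounkov~\cite{CO}, in our
normalization. Its two forms are related by the standard character identity
of~\cite[Theorem 2.11]{NY}.

\begin{theorem}\label{tco}
With $m=N-\kappa$,
\begin{align*}
\av{J_\lambda,E(N,1)J_\mu}
&=\prod_{s\in\lambda}\big(N+\alpha\,{\rm arm}_\lambda(s)+{\rm leg}_\mu(s)+1\big)
\prod_{s\in\mu}\big(\alpha-N+\alpha\,{\rm arm}_\mu(s)+{\rm leg}_\lambda(s)\big)\\
&=\prod_{s\in\lambda}(c(s)+m)\prod_{s'\in\mu}(c(s')-m)
\prod_{s\in\lambda,\,s'\in\mu}S(m+c(s)-c(s')).
\end{align*}
\end{theorem}

Let $\Gamma$ be a finite tree. We call its vertices {\em nodes}, and write
$u\sim v$ for adjacency. Attach to each node $v$ a number $a_v$, and an
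expression $P_v(\xi)$ that is an indeterminate $q_v$ times a polynomial
in~$\xi$. Given a partition $\lambda_v$ for each node, call $a_v+c(s)$ the
{\em label} of a box $s$ at $v$, and let $\cL_v$ be the set of labels of the
boxes of $\lambda_v$. Define
\begin{equation}\label{wt}
\wt=\prod_v\frac{\prod_{z\in\cL_v}P_v(z)}{j_{\lambda_v}}
\prod_{{\rm edges}\ uv}\Big(\prod_{z\in\cL_u}(z-a_v)\prod_{z'\in\cL_v}(z'-a_u)
\prod_{z\in\cL_u,\,z'\in\cL_v}S(z-z')\Big).
\end{equation}
By Theorem~\ref{tco}, the factor of an edge $uv$ is a polynomial in $a_u-a_v$.
Let $\cZ=\sum\wt$, summed over all tuples $(\lambda_v)$. This is a power series
in the $q_v$ with constant term~$1$.

\subsection{The star associated with rational weights}
Now take $\Gamma$ to be the star with centre $0$ and arms
$(i,1),\ldots,(i,d_i-1)$, for $i=1,2,3$. We read $(i,0)$ as $0$.

\begin{proposition}\label{pstar}
Let $p^{(i)}_k=\sum_{r=1}^{d_i}N_{i,r}x_{i,r}^k$. Put
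$$q_0=t\,x_{1,1}x_{2,1}x_{3,1},\qquad
q_{i,r}=\frac{x_{i,r+1}}{x_{i,r}}\quad(1\le r<d_i),$$
$$a_{i,r}=r\kappa-N_{i,1}-\cdots-N_{i,r}\quad(0\le r\le d_i),\qquad
P_v(\xi)=q_v\prod_{i:\ v=(i,d_i-1)}(\xi-a_{i,d_i}).$$
Then $H=\alpha q_0\,\partial\log\cZ/\partial q_0$.
\end{proposition}
\proof Consider one arm, and omit $i$ from the notation. The second exponential
in $E$ translates the $p_k$, so
$$E(N_1,x_1)\cdots E(N_d,x_d)\,1
=U\exp\Big(\frac1\alpha\sum_{k\ge1}\frac{p_k}k\sum_rN_rx_r^k\Big),$$
where $U=\prod_{r<r'}(1-x_{r'}/x_r)^{-(b-N_r)N_{r'}/\alpha}$. The inner product
of the right side with $J_\lambda$ is $UJ_\lambda(\bp^{(i)})$. On the left,
expand in Jack functions after each operator. With $\mu^0=\lambda$ and
$\mu^d=\emptyset$ this gives
$$UJ_\lambda(\bp^{(i)})=x_1^{|\lambda|}\sum_{\mu^1,\ldots,\mu^{d-1}}\
\prod_{r=1}^{d-1}\frac{q_r^{|\mu^r|}}{j_{\mu^r}}
\prod_{r=1}^d\av{J_{\mu^{r-1}},E(N_r,1)J_{\mu^r}}.$$
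Since $N_r-\kappa=a_{r-1}-a_r$, Theorem~\ref{tco} identifies the $r$th inner
product with an edge factor in~(\ref{wt}) for $r<d$, and with
$\prod_{z\in\cL_{d-1}}(z-a_d)$ for $r=d$. Substituting in~(\ref{ZH}), we find
that $\cZ$ is $Z$ times the three factors $U$. These do not involve $q_0$.
\hfill\qed

\section{Determination of the loop equations}\label{Sloop}
In this section the $a_v$ are complex numbers with distinct imaginary parts,
and series in the $q_v$ are treated one coefficient at a time. For a tuple of
partitions define
$$Y_v(\xi)=(\xi-a_v)\prod_{z\in\cL_v}S(\xi-z),\qquad
B_v(\xi)=\frac{P_v(\xi)\prod_{u\sim v}Y_u(\xi)}{Y_v(\xi+\kappa)Y_v(\xi-\kappa)}.$$
The product for $Y_v$ telescopes. It has a simple zero at $z-\kappa$ for each
label $z$ of a box that can be added to $\lambda_v$, a simple pole at
$z+\kappa$ for each label $z$ of a box that can be removed, and no other zeros
or poles. All of these points lie on the line $a_v+\R$.

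\subsection{Cancellation at a single node}
For $l\ge0$ let
$$\chi_v(y_1,\ldots,y_l)=\prod_{j=1}^lY_v(y_j)\sum_{I\subseteq\{1,\ldots,l\}}\
\prod_{i\in I}B_v(y_i-\kappa)\prod_{i\in I,\,j\notin I}S(y_i-\kappa-y_j).$$

\begin{lemma}\label{lone}
Fix the partitions at the nodes other than $v$. Then
$$\prod_{i\ne j}(2\kappa+y_i-y_j)\sum_{\lambda_v}\wt\cdot\chi_v(y_1,\ldots,y_l)$$
is holomorphic at each point of $(a_v+\R)^l$.
\end{lemma}
\proof Let $Q=P_v\prod_{u\sim v}Y_u$. It does not depend on $\lambda_v$ and has
no pole on $a_v+\R$, and
$Y_v(y)B_v(y-\kappa)=Q(y-\kappa)/Y_v(y-2\kappa)$. The poles along
$y_i-y_j=2\kappa$ have been cleared. Those along $y_i=y_j$ are at most simple,
and are therefore absent by symmetry. It remains to consider simple poles along
hyperplanes $y_i=z+\kappa$.

The terms with such a pole fall into pairs $(\lambda+s,I)$ and
$(\lambda,I\cup\{i\})$, where $i\notin I$ and $s$ is a box with label $z$ that
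can be added to $\lambda$. The two terms have the same degree in $q_v$. Write
$Y$ for the function $Y_v$ of $\lambda$, so that the function of $\lambda+s$ is
$Y(\xi)S(\xi-z)$. At $y_i=z+\kappa$, the factors that involve any other
variable $y_j$ agree in the two terms. Indeed, for $j\notin I$ both terms
contain $Y(y_j)S(y_j-z)$. For $j\in I$ the first term contains an additional
$S(y_j-2\kappa-z)$ in both its numerator and its denominator.

By~(\ref{wt}), the sum of the two residues is therefore a multiple of
\begin{equation}\label{resid}
-\frac\alpha b\,\frac{Y(z+\kappa)}{j_{\lambda+s}}+\frac1{j_\lambda Y'(z-\kappa)}.
\end{equation}
Now $E(0,1)$ is the identity plus terms that lower the degree, so
$j_\lambda=\av{J_\lambda,E(0,1)J_\lambda}$. Theorem~\ref{tco} then gives
$$\frac{j_{\lambda+s}}{j_\lambda}=\lim_{m\to-\kappa}Y(z+m)Y(z-m)S(m)
=\frac\alpha b\,Y'(z-\kappa)Y(z+\kappa),$$
and (\ref{resid}) is zero. \hfill\qed

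\subsection{Iterated residues}
We shall combine the $\chi_v$ into an expression for which this cancellation
occurs at every node. Let $\eps(z)=1-e^{-z}$. In this subsection and the next,
a {\em polynomial} in the integration variables $z_1,\ldots,z_n$ means a
polynomial in $e^{z_1},\ldots,e^{z_n}$, and $\Delta=e^{z_1+\cdots+z_n}$. A
{\em kernel} is a Laurent polynomial divided by a product of factors
$\eps(m\kappa+z_i-z_j)$ and $\eps(m\kappa\pm z_i)$, where each $m$ is a
positive integer. The symbol $\oint$ denotes the mean over the torus
$|e^{z_i}|=1$, and {\em the lattice} is $(\kappa\Z)^n$.

\begin{lemma}\label{lres}
For each kernel $K$ there is a finite linear combination $\cR_K$ of partial
derivatives evaluated at points of the lattice, and an integer $r$, such that
$\oint Kf=\cR_K(f)$ for every polynomial $f$ divisible by $\Delta^r$.
\end{lemma}
\proof Change the radii of the circles to distinct numbers close to, but
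different from,~$1$. Then no factor of the above form vanishes on the torus,
even if $m$ is allowed to be any integer. Integrate over $e^{z_1}$ by residues.
For large $r$ there is no pole at the origin, and the other poles are at points
$z_1=m\kappa$ or $z_1=z_j+m\kappa$. Each residue is a sum of derivatives of $f$
at such a point, multiplied by functions of the remaining variables that do not
depend on $f$ and have denominators of the same form. These derivatives are
still divisible by high powers of the remaining $e^{z_j}$, so the process can
be repeated. \hfill\qed

\medskip
The functional $\cR_K$ can be applied to any function that is holomorphic near
the lattice.

Fix a node $w$. For a vector $\bn=(n_v)$ of nonnegative integers take variables
$z_{v,i}$, $1\le i\le n_v$. An {\em adjacent pair} $\{z,z'\}$ consists either
of two variables at adjacent nodes, or of a variable at $w$ and the constant
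$0$. Define
\begin{align*}
K_\bn&=\prod_v\prod_{i\ne j}\eps(z_{v,i}-z_{v,j})\,\eps(2\kappa+z_{v,i}-z_{v,j})
\prod_{\{z,z'\}}\frac1{\eps(\kappa+z-z')\,\eps(\kappa-z+z')},\\
\Omega_\bn&=\prod_v\frac{(b/\alpha)^{n_v}}{n_v!}
\prod_{i\ne j}\frac1{S(\kappa+z_{v,i}-z_{v,j})}\prod_{\{z,z'\}}S(z-z'),
\end{align*}
where the last products are over adjacent pairs. We have
$1/S(\kappa+z)=z(z+2\kappa)/((z+\alpha)(z-1))$, and neither $1$ nor $\alpha$
lies in $\kappa\Z$. Hence $\Theta_\bn=\Omega_\bn/K_\bn$ is holomorphic near the
lattice.

Call a function {\em symmetric} if it is symmetric in the variables at each
node. By interpolation and averaging, a symmetric function that is holomorphic
near the lattice can be matched, to any order at any finite set of lattice
points, by a symmetric polynomial divisible by any given power of $\Delta$. We
refer to this as {\em approximation}.

\begin{lemma}\label{lfin}
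If $n_w<\sum_vn_v^2-\sum_{{\rm edges}\ uv}n_un_v$, then $\cR_{K_\bn}$ vanishes
on symmetric functions. If $\Gamma$ is a Dynkin diagram, this holds for all but
finitely many $\bn$.
\end{lemma}
\proof Let $G=\prod_vGL_{n_v}(\C)$, with Lie algebra $\mathfrak g$, act on
$$X=T^*\Big(\C^{n_w}\oplus\bigoplus_{{\rm edges}\ uv}
{\rm Hom}(\C^{n_u},\C^{n_v})\Big).$$
Let $\cal A$ be the quotient of $\C[X]$ by the components of the quadratic
moment map, and let
${\cal S}=\bigoplus_{r\ge0}({\cal A}\otimes\det^r)^G$. Then
${\rm Proj}\,{\cal S}$ is a quiver variety. By Nakajima~\cite[Section 3]{Na} it
is either empty or smooth of dimension $2(n_w-\sum n_v^2+\sum n_un_v)$. Under
our hypothesis it is empty, so the part of ${\cal S}$ of positive degree is
nilpotent.

Let $V$ be a rational representation of $G$, with character $f$. Consider the
Koszul complex $\C[X]\otimes\bigwedge\mathfrak g$ of the moment map, graded
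with linear functions in degree $1$ and $\mathfrak g$ in degree $2$. By the
Weyl integration formula, $\oint K_\bn f\Delta^r$ is a constant times the
graded Euler characteristic of
$$\Big(\C[X]\otimes{\textstyle\bigwedge}\mathfrak g\otimes V\otimes
{\det}^r\Big)^G,$$
evaluated at $e^{-\kappa}$. The Koszul homology is a finitely generated
$\cal A$-module and $G$ is reductive. Therefore the homology of these
complexes, summed over $r\ge0$, is a finitely generated $\cal S$-module, and it
vanishes for large $r$.

Thus $\cR_{K_\bn}(f\Delta^r)=0$ for large $r$. It is an exponential polynomial
in $r$, so it also vanishes at $r=0$. Characters span the symmetric Laurent
polynomials, and the first assertion follows by approximation. For a Dynkin
diagram the quadratic form in the statement is positive definite, which gives
the second. \hfill\qed

\subsection{The loop equations}
Let $\Gamma$ be a Dynkin diagram. For $\xi$ off the lines $a_v+\R$, define
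\begin{equation}\label{Xdef}
\cX_w(\xi)=Y_w(\xi)\sum_\bn
\cR_{K_\bn}\Big(\Theta_\bn\prod_{v,i}B_v(\xi+z_{v,i})\Big).
\end{equation}
By Lemma~\ref{lfin}, this is $Y_w(\xi)$ times a polynomial, with constant
coefficients and constant term~$1$, in finitely many shifted derivatives
$B_v^{(k)}(\xi+c)$, where $k\ge0$ and $c\in\kappa\Z$. For a single node it is
$Y(\xi)+P(\xi-\kappa)/Y(\xi-2\kappa)$.

\begin{theorem}\label{tloop}
Each coefficient, with respect to the $q_v$, of $\sum\wt\cdot\cX_w(\xi)$ is a
polynomial in $\xi$.
\end{theorem}
\proof Each coefficient is a rational function of $\xi$ with poles only on the
lines $a_v+\R$. Fix $v$. We show that there is no pole on its line, by
integrating first over the variables at $v$.

Let $\bn'$ be $\bn$ with $n_v$ replaced by $0$. Let $y_1,\ldots,y_l$ be the
variables at the nodes adjacent to $v$, together with $0$ if $v=w$. Put
$$\Pi=\prod_{i\ne j}\eps(2\kappa+y_i-y_j),\qquad K'=K_{\bn'}/\Pi,$$
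so that $K'$ is a kernel. For $I\subseteq\{1,\ldots,l\}$ with $|I|=n_v$, write
$f|_I$ for the result of setting the variables at $v$ equal to the
$y_i-\kappa$, $i\in I$.

Let $f$ be a symmetric polynomial divisible by a high power of $\Delta$. In the
integral of $K_\bn f$ over the variables at $v$, the poles inside the contour
are at $z_{v,k}=y_i-\kappa$. The factors $\eps(z_{v,k}-z_{v,k'})$ eliminate the
terms in which an index $i$ is used twice. The integral is therefore
$K'\Lambda f$, where
$$\Lambda f=\frac{n_v!\,\Pi}{\eps(2\kappa)^{n_v}}\sum_{|I|=n_v}f|_I
\prod_{i\in I,\,j\notin I}\frac1{\eps(y_i-y_j)\,\eps(2\kappa+y_j-y_i)}.$$
The poles along $y_i=y_j$ cancel in pairs. Hence $\Lambda f$ is again a
polynomial divisible by high powers of the remaining variables, and
\begin{equation}\label{fub}
\cR_{K_\bn}(f)=\cR_{K'}(\Lambda f).
\end{equation}
For the same reason, $\Lambda f$ is holomorphic near the lattice whenever $f$
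is symmetric and holomorphic there. Moreover, $\Lambda f$ vanishes to high
order at a point if every $f|_I$ does. By approximation, (\ref{fub}) holds for
all such $f$.

Take $f=\Theta_\bn\varphi$, with $\varphi$ symmetric. Then $K'\Lambda f$ is the
corresponding sum of residues of $\Omega_\bn\varphi$. In the term indexed by
$I$, the residues of $S$ cancel $(b/\alpha)^{n_v}$. For distinct $i,j\in I$,
the factor $S(y_i-\kappa-y_j)$ cancels $1/S(\kappa+y_j-y_i)$. So
$$\Lambda(\Theta_\bn\varphi)=\Theta_{\bn'}\Pi\sum_{|I|=n_v}\varphi|_I
\prod_{i\in I,\,j\notin I}S(y_i-\kappa-y_j).$$
Summing over $n_v$, with $\bn'$ fixed, we find that the corresponding terms
of~(\ref{Xdef}) add up to
$$\cR_{K'}\big(\Theta_{\bn'}\,\psi\,\Pi\,\chi_v(\xi+y_1,\ldots,\xi+y_l)\big),
\qquad
\psi=\frac{Y_w(\xi)\prod_{u\ne v}\prod_iB_u(\xi+z_{u,i})}{\prod_jY_v(\xi+y_j)}.$$
Every occurrence of $Y_v$ cancels from $\psi$. Thus $\psi$ does not depend on
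$\lambda_v$, and it is holomorphic when $\xi\in a_v+\R$ and the $z_{u,i}$ are
real. Multiply by $\wt$ and sum over $\lambda_v$. By Lemma~\ref{lone} the
argument of $\cR_{K'}$ becomes holomorphic, jointly in $\xi$ and the $z_{u,i}$,
for $\xi\in a_v+\R$ and $(z_{u,i})$ in the lattice. Hence there is no pole on
$a_v+\R$. \hfill\qed

\section{Algebraicity of the genus expansion}\label{Salg}

\subsection{Equations with one catalytic variable}
Put $\zeta=1/\xi$. For a Laurent series $f$ in $\zeta$, let $[f]_-$ be the part
that contains the negative powers of $\xi$. We need the following case of
Popescu's nested approximation theorem~\cite{Po} (see also Rond~\cite{Ro}).

\begin{theorem}\label{tpop}
Let a finite system of equations be given by algebraic power series, over $\C$,
in variables $\bx=(x_1,\ldots,x_n)$, $\zeta$ and finitely many unknowns.
Suppose that it has a solution in $\C[[\bx,\zeta]]$ without constant terms, in
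which certain unknowns do not involve $\zeta$. Then it has a solution in
algebraic power series without constant terms, in which the same unknowns do
not involve $\zeta$.
\end{theorem}

\begin{lemma}\label{lcat}
Let $\beta_1,\ldots,\beta_k\in\zeta\C[[\bx,\zeta]]$ be algebraic. Let
$\Phi_i(\bx,\zeta,f_1,\ldots,f_k)$ be algebraic power series that vanish at
$\bx=0$, and let $r\ge0$. Then the system
$$f_i=\beta_i+\big[\zeta^{-r}\Phi_i(\bx,\zeta,f_1,\ldots,f_k)\big]_-\qquad
(1\le i\le k)$$
has exactly one solution in $\zeta\C[[\bx,\zeta]]$, and this solution is
algebraic.
\end{lemma}
\proof Existence and uniqueness follow by induction on the degree in $\bx$.
Write $f_i=\beta_i+\zeta\phi_i$. The system holds if and only if there are
$c_{i,j}\in\C[[\bx]]$ with
$$\zeta^{r+1}\phi_i+\sum_{j=0}^rc_{i,j}\zeta^j
=\Phi_i(\bx,\zeta,\beta_1+\zeta\phi_1,\ldots,\beta_k+\zeta\phi_k).$$
Here the $\phi_i$ and $c_{i,j}$ have no constant terms. Theorem~\ref{tpop}
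gives an algebraic solution of these equations, and by uniqueness it yields the
same $f_i$. \hfill\qed

\subsection{The genus expansion of the loop equations}
We introduce a parameter $\hbar$ by replacing $a_v$ by $a_v/\hbar$ and
$P_v(\xi)$ by $\hbar^{\deg v-2}P_v(\hbar\xi)$, and then multiplying $\xi$, the
labels and the $Y_v$ by $\hbar$. The effect is as follows. The labels become
$a_v+\hbar c(s)$. In~(\ref{wt}) and in $Y_v$, $S(z)$ becomes $S(z/\hbar)$ and
$j_\lambda$ becomes $\hbar^{2|\lambda|}j_\lambda$. The shifts $\pm\kappa$ in
$B_v$ become $\pm\hbar\kappa$. Finally, $\cX_w/Y_w$ becomes the same polynomial
as before, in the quantities $\hbar^kB_v^{(k)}(\xi+\hbar c)$.

Now take
$$P_v(\xi)=q_v\,\pi_v(\xi)\exp\sum_{k\ge0}s_{v,k}\xi^k,$$
where the $s_{v,k}$ are indeterminates, and $\pi_v$ is monic with indeterminate
roots. Let $\bf a$ consist of these roots and the $a_v$, and write
${\bf q}=(q_v)$, ${\bf s}=(s_{v,k})$ and $\av f=\cZ^{-1}\sum\wt\cdot f$.
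Expanding at $\xi=\infty$, we obtain from Theorem~\ref{tloop}
\begin{equation}\label{loop}
\big[\av{\cX_w(\xi)}\big]_-=0\qquad\mbox{for every node } w.
\end{equation}
Indeed, for any given monomial in $\bf s$ the exponential may be truncated to a
polynomial. Each coefficient in~(\ref{loop}) is then an element of
$\C[{\bf a},\hbar^{\pm1}]$, which vanishes when $\hbar>0$ and the $a_v$ have
distinct imaginary parts, and so vanishes identically.

Let $F=\hbar^2\log\cZ$, and
$$L(\xi)=\hbar^{-2}\log S(\xi/\hbar)
=\sum_{m\ge1}\frac{(\kappa^{2m}-\eta^{2m})\,\hbar^{2m-2}}{m\,\xi^{2m}}.$$
Write $L(\xi-z)=\sum_kL_k(\xi)z^k$, and define
$\nabla_v(\xi)=\sum_kL_k(\xi)\,\partial/\partial s_{v,k}$. This operator is
divisible by $\zeta^2$, and
\begin{equation}\label{first}
[\zeta^2]\,\nabla_v(\xi)F=-\alpha\frac{\partial F}{\partial s_{v,0}}
=-\alpha q_v\frac{\partial F}{\partial q_v}.
\end{equation}
The operator $\hbar^2\nabla_v(\xi)$ multiplies $\wt$ by
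$\log(Y_v(\xi)/(\xi-a_v))$. Hence, for integers $k_i$,
\begin{equation}\label{cum}
\Big\langle\prod_iY_{v_i}(\xi_i)^{k_i}\Big\rangle
=\prod_i(\xi_i-a_{v_i})^{k_i}\,
\exp\sum_{m\ge1}\frac{\hbar^{2m-2}}{m!}
\Big(\sum_ik_i\nabla_{v_i}(\xi_i)\Big)^mF.
\end{equation}
The expectation $\av{\cX_w(\xi)}$ is a finite linear combination of terms
obtained from~(\ref{cum}) by multiplying by factors $P_v(\xi_i)$, applying
operators $\hbar\,\partial/\partial\xi_i$, and setting $\xi_i=\xi+\hbar c_i$.
Every term except $\av{Y_w(\xi)}$ has at least one factor $P_v$, and so at
least one factor~$q_v$.

\begin{lemma}\label{lreg}
The series $F$ contains no negative power of $\hbar$.
\end{lemma}
\proof Let $F_n$ be the part of $F$ of degree $n\ge1$ in $\bf q$. It contains
no power of $\hbar$ below $\hbar^{2-2n}$. Suppose that $n$ is least such that
$F_n$ contains a negative power, and let $\hbar^{-r}\Psi$ be its lowest term.
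In degree $n$, the coefficient of $\hbar^{-r}$ in $\av{\cX_w(\xi)}$ comes from
$\av{Y_w(\xi)}$ alone, and equals $(\xi-a_w)\nabla_w(\xi)|_{\hbar=0}\Psi$. The
coefficient of $\zeta$ in~(\ref{loop}) therefore gives
$q_w\partial\Psi/\partial q_w=0$. Summing over $w$ gives $n\Psi=0$, a
contradiction. \hfill\qed

\begin{theorem}\label{talg}
Let $\Gamma$ be a Dynkin diagram. For each node $v$ and each $g\ge0$, the
coefficient of $\hbar^g$ in $q_v\,\partial F/\partial q_v$, at ${\bf s}=0$, is
an algebraic power series in $\bf q$ and $\bf a$.
\end{theorem}
\proof For $g\ge0$ and $m\ge1$ let
$$W_{g,m}(v_1,\xi_1;\ldots;v_m,\xi_m)
=[\hbar^g]\,\nabla_{v_1}(\xi_1)\cdots\nabla_{v_m}(\xi_m)F\,\big|_{{\bf s}=0}.$$
This is a power series in $\bf q$, $\bf a$ and the $\zeta_i=1/\xi_i$. It is
divisible by each $\zeta_i^2$ and vanishes at ${\bf q}=0$. Put
$$\overline Y_v(\xi)=(\xi-a_v)\exp W_{0,1}(v,\xi).$$
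We prove that the $\overline Y_v$, and the $W_{g,m}$ with $(g,m)\ne(0,1)$, are
algebraic. The theorem then follows from~(\ref{first}), where for $g=0$ we use
$[\zeta^2]W_{0,1}=[\zeta^2]\,\overline Y_v/(\xi-a_v)$.

\medskip\noindent{\em The case $(g,m)=(0,1)$.}
Let $I_w$ be obtained from $\cX_w$ by putting ${\bf s}=0$, ignoring the shifts,
and discarding the terms that contain derivatives. It is a Laurent polynomial
in the $Y_u$ over $\C[\xi,{\bf q},{\bf a}]$, and it reduces to $Y_w$ at
${\bf q}=0$. By Lemma~\ref{lreg} and~(\ref{cum}), the coefficient of $\hbar^0$
in~(\ref{loop}) is $[I_w(\overline Y)]_-=0$. With
$f_u=\overline Y_u-(\xi-a_u)$ this reads
$$f_w=-\big[I_w(\overline Y)-\overline Y_w\big]_-,\qquad
\overline Y_u=\zeta^{-1}(1-a_u\zeta+\zeta f_u).$$
The expression in brackets is a power of $\zeta^{-1}$ times a rational power
series in ${\bf q},{\bf a},\zeta$ and the $f_u$, and it vanishes at
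${\bf q}=0$. Lemma~\ref{lcat} applies.

\medskip\noindent{\em The inductive step.}
Order the pairs $(g,m)$ lexicographically, and let $(g,m)\ne(0,1)$. Apply
$\nabla_{v_2}(\xi_2)\cdots\nabla_{v_m}(\xi_m)$ to~(\ref{loop}), put
${\bf s}=0$, and take the coefficient of $\hbar^g$. The operator
$\nabla_{v_j}(\xi_j)$ acts either on an occurrence of $F$, or on a factor
$P_{v_j}(\xi')$, which it multiplies by $L(\xi_j-\xi')$. After the shifts are
expanded by Taylor's theorem, the result is a finite sum of terms
\begin{equation}\label{term}
\Big[f\prod_{j=2}^m(\xi_j-\xi)^{-r_j}\Big]_-,\qquad r_j\ge0,
\end{equation}
in which each $(\xi_j-\xi)^{-1}$ is expanded in nonnegative powers of $\xi$.
Here $f$ is a product of a polynomial in $\xi,{\bf q},{\bf a}$, of the
$\overline Y_u^{\pm1}$ and their derivatives, and of series $W_{g',m'}$ and
their derivatives, with some arguments set equal to $\xi$. The series $W_{0,1}$
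occurs only through the $\overline Y_u$.

A series $W_{g,m'}$ uses all of the available powers of $\hbar$. It therefore
comes from the first term of the sum in~(\ref{cum}), is not differentiated, and
has exactly one argument equal to $\xi$. Hence $m'\le m$, and the terms with
$m'=m$ add up to
\begin{equation}\label{lin}
\Big[\sum_u\overline Y_u\frac{\partial I_w}{\partial Y_u}(\overline Y)\,
W_{g,m}(u,\xi;v_2,\xi_2;\ldots;v_m,\xi_m)\Big]_-.
\end{equation}
In each of the other terms, $f$ is algebraic by the induction hypothesis. So is
$[f]_-$, since it is obtained by removing finitely many powers of $\xi$.
Moreover
$$\Big[\frac{f}{\xi_j-\xi}\Big]_-=\frac{[f]_-(\xi)-[f]_-(\xi_j)}{\xi_j-\xi},$$
as one checks on powers of $\xi$. The right side depends only on $[f]_-$, and
is again an algebraic power series. By iteration, all of the other
terms~(\ref{term}) are algebraic power series divisible by $\zeta$.

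Put $f_u=(\xi-a_u)W_{g,m}(u,\xi;v_2,\xi_2;\ldots;v_m,\xi_m)$, which is
divisible by $\zeta$. At ${\bf q}=0$ we have
$\overline Y_u\,\partial I_w/\partial Y_u=\delta_{u,w}(\xi-a_w)$. Thus
(\ref{lin}) has the form $f_w-[\zeta^{-r}\Phi_w]_-$, where $\Phi_w$ is linear
in the $f_u$, with algebraic coefficients that vanish at ${\bf q}=0$.
Lemma~\ref{lcat}, with $\bx=({\bf q},{\bf a},\zeta_2,\ldots,\zeta_m)$,
completes the induction. \hfill\qed

\subsection{Proof of Theorem~\ref{main}}
Only the first part remains. Suppose that (\ref{ade}) holds, so that the star
of Proposition~\ref{pstar} is a Dynkin diagram. In that proposition, replace
$N_{i,r}$ by $N_{i,r}/\hbar$ and $t$ by $\hbar t$. This multiplies $H_g$ by
$\hbar^{g-2}$.

The degree of a node, added to the number of linear factors in its $P_v$, is
$3$ at the centre and $2$ elsewhere. The effect on $\cZ$ is therefore exactly
the rescaling of the last subsection, and
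$$\sum_g\hbar^gH_g=\alpha q_0\frac{\partial F}{\partial q_0}\qquad\mbox{at}\quad
{\bf s}=0,\quad a_{i,r}=r\kappa\hbar-N_{i,1}-\cdots-N_{i,r}.$$
By Taylor's theorem, $H_g$ is a finite linear combination of derivatives of the
series in Theorem~\ref{talg}, evaluated at $a_{i,r}=-N_{i,1}-\cdots-N_{i,r}$.
Hence it is algebraic over the field generated over $\C$ by $t$, the $N_{i,r}$
and the $x_{i,r}$.

For these weights, $\sum_kp_kz^k=\sum_rN_rx_rz/(1-x_rz)$ is the partial
fraction decomposition of~(\ref{order}). The $2d$ coefficients $A_r,C_r$ are
algebraically independent, and the $N_r$ and $x_r$ are algebraic over the field
that they generate. It follows that $H_g$ is algebraic over $\C\mathbb K$ for
every irrational $\alpha>1$.

Each $H_{g,j}$ is a linear combination of the values of $H_g$ at $g+1$ such
numbers $\alpha$, so it too is algebraic over $\C\mathbb K$. The existence of a
polynomial equation of given degrees is a linear problem with rational
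coefficients, and therefore $H_{g,j}$ is algebraic over $\mathbb K$.
\hfill\qed

\end{document}
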